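\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\DD{\mathbb D}
\def\mm{\mathfrak m}
\def\ad{{\rm ad}}
\def\ord{{\rm ord}}

\begin{document}

\title[A quantum Bia\l ynicki-Birula theorem]{A quantum version of Bia\l ynicki-Birula's theorem on conjugacy of tori for Weyl and Heisenberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We study actions of an $n$-dimensional torus on the quantization of affine $2n$-space in characteristic $0$. For the Weyl algebra over $k[\hbar]$, that is, the enveloping algebra of the Heisenberg Lie algebra, we prove that every faithful $k[\hbar]$-linear action is conjugate to the standard one. For the Weyl algebra $A_n$ over $k$ we prove conjugacy under Morita autoequivalences, and conjugacy under automorphisms for semisimple groups of rank $n$ without factors of rank one. The proofs use the shift of weights by root vectors and Bernstein's inequality.
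\end{abstract}

\maketitle

\section{Introduction}

A conjugacy theorem for tori shows that a root space decomposition belongs to an algebra and does not depend on how the algebra is presented. Chevalley proved such a theorem for simple Lie algebras, and Peterson and Kac \cite{PK} for symmetrizable Kac--Moody algebras. For polynomial rings it is due to Bia\l ynicki-Birula \cite{BB}: all $n$-dimensional tori of automorphisms of $k[x_1,\dots,x_n]$ are conjugate. Elishev, Kanel-Belov, Razavinia, Yu and Zhang \cite{E} extended this to free associative algebras. With deformation quantization in view, they conjectured the analogue for the symplectic Poisson algebra in $2n$ variables.

This paper is about the quantum problem. For the first Weyl algebra it is answered by Dixmier's classification of strictly semisimple elements \cite{Di} (see also \cite{J}). We know of no earlier conjugacy theorem for $A_n$ with $n\geq 2$. The proofs in \cite{BB} and \cite{E} start from a fixed point and a positive grading, and a simple algebra has neither. Dixmier's proof reduces degrees by triangular automorphisms, and no such reduction is available for $n\geq2$.

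Let $U_n$ be the enveloping algebra of the Heisenberg Lie algebra of dimension $2n+1$, with centre $k[\hbar]$. Our main result, Theorem~\ref{main}, solves the problem for $U_n$ and every $n$: {\it all $n$-dimensional tori of $k[\hbar]$-automorphisms of $U_n$ are conjugate, and so are all $(n+1)$-dimensional tori of $k$-automorphisms}. No larger tori exist. This rests on Theorem~\ref{structure}, which shows that {\it every $n$-dimensional torus of automorphisms of $A_n$ is conjugate to the standard one under a Morita autoequivalence}. Two further consequences concern $A_n$ itself. Semisimple groups of rank $n$ without factors of rank one are conjugate into ${\rm Sp}_{2n}$ (Corollary~\ref{semisimple}). An endomorphism taking the Euler operators to ad-diagonalizable elements is an automorphism (Corollary~\ref{dixmier}), although Dixmier's conjecture is false in general \cite{Lo}.

One point is left open. For an arbitrary $n$-dimensional torus acting on $A_n$, we do not prove that the Morita autoequivalence can be chosen to be an automorphism. We reduce this to the freeness of an explicit bimodule. It would follow from a positive answer to the question of Belov-Kanel and Kontsevich \cite[\S 8.3]{BK} whether every Morita autoequivalence of $A_n$ comes from an automorphism. The answer is positive for $n=1$ \cite{St}. For work on the general case see \cite{Do} and \cite{BEY}, neither of which is used here.

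Several of our tools have predecessors. The algebras of \S\ref{maya} and their Morita equivalence with $A_1$ come from the theory of differential operators on curves \cite{SS,CH,BW}. Describing a graded simple ring through the orbits of a shift on its degree zero part is the method of Bell and Rogalski \cite{BR} for $\ZZ$-gradings; see also \cite{Si}. Supports of weight modules cut out by hyperplanes appear in \cite{MV}, and a related combinatorics of orbits of divisors in \cite{HR}. In our problem neither the degree zero part nor the hyperplanes are given, and most of the work consists in finding them.

\section{Weyl and Heisenberg algebras}\label{notation}

Throughout, $k$ is an algebraically closed field of characteristic $0$ and $\NN=\{0,1,\dots\}$. Group actions on algebras are rational. An action of a torus $T$ is thus a grading by its character lattice $M$. It is faithful if and only if the weights that occur generate $M$.

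\smallskip

\noindent{\bf The Weyl algebra.} Let $W=A_n(k)$ have generators $x_i,\partial_i$. It is a simple noetherian domain with unit group $k^\times$, and its skew field of fractions $\DD$ has centre $k$. The standard torus $T_n$ gives $x_i$ and $\partial_i$ the weights $e_i$ and $-e_i$, where $(e_i)$ is the standard basis of $\ZZ^n$.

Let $F_mW$ be the Bernstein filtration, so that $\dim F_mW=\binom{m+2n}{2n}$. The associated degree extends to $\DD$, with $\deg ab=\deg a+\deg b$ and $\deg(a+b)\leq\max(\deg a,\deg b)$. It is nonnegative on $W\setminus 0$ and positive on $W\setminus k$. Moreover
\begin{equation}\label{bracket}
\deg\,[a,b]\leq \deg a+\deg b-2\qquad (a,b\in\DD).
\end{equation}
Indeed, the elements $u$ with $\deg(u-1)\leq-2$ form a normal subgroup of $\DD^\times$. The quotient is generated by the images of elements of $W$, and these commute.

We use the following known results.

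\begin{theorem}\label{facts}
{\rm (a)} The Hochschild cohomology groups $HH^1(W)$ and $HH^2(W)$ vanish.

\smallskip\noindent
{\rm (b)} Let $N=Wv\neq0$ be a cyclic module. For large $m$, $\dim F_mW\,v$ is a polynomial in $m$ with leading term $em^d/d!$, where $e\geq1$ and $d\geq n$. If $d=n$, then ${\rm Ext}^a_W(N,W)=0$ for $a<n$.

\smallskip\noindent
{\rm (c)} If $G\subset T_n$ is a finite subgroup, then $K_0(W^G)\simeq\ZZ^{|G|}$.

\smallskip\noindent
{\rm (d)} Let $a$ be an element of a division ring, algebraic over the centre, with minimal polynomial $f$. Then $f=(X-a_1)\cdots(X-a_m)$ for some conjugates $a_j$ of $a$.
\end{theorem}

\begin{proof}
For (a) see \cite{Sr}, and for (b) see \cite[Chapters 1 and 2]{Bj}. In (c) the group acts by outer automorphisms, so $W\rtimes G$ is simple and Morita equivalent to $W^G$ \cite[\S 7.8]{MR}. Quillen's theorem on filtered rings \cite[\S6, Theorem 7]{Q} gives $K_0(W\rtimes G)\simeq K_0(kG)$. Part (d) is Wedderburn's factorization theorem \cite[(16.9)]{La}.
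\end{proof}

\noindent{\bf The Heisenberg algebra.} Let $R=k[\hbar]$. The algebra $U=U_n$ is generated over $R$ by $x_i,y_i$ $(1\leq i\leq n)$, with
$$
[y_i,x_j]=\delta_{ij}\hbar,\qquad [x_i,x_j]=[y_i,y_j]=0 .
$$
It is a free $R$-module, its centre is $R$, and its units are scalars. The fibre $U^\lambda=U/(\hbar-\lambda)U$ is isomorphic to $W$ for $\lambda\in k^\times$, and $U^0=k[x,y]$. The standard torus, again denoted by $T_n$, gives $x_i,y_i,\hbar$ the weights $e_i,-e_i,0$.

\section{Algebras attached to Maya diagrams}\label{maya}

A {\it Maya diagram} is a subset $S\subset\ZZ$ whose symmetric difference with $\NN$ is finite. The translates of $\NN$ are called {\it half-lines}. We say that two integers are {\it on the same side} of $S$ if both or neither belong to $S$.

Put $X=x\partial$ and $V_S={\rm span}\{x^j: j\in S\}$. Let $P(S,S')$ be the space of operators in $k[x^{\pm1}][\partial]$ that take $V_{S'}$ into $V_S$. It is $\ZZ$-graded, and its component of degree $a$ is
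$$
x^a\prod_{j\in S',\ j+a\notin S}(X-j)\cdot k[X].
$$
Let $D(S)=P(S,S)$. Its component of degree $a$ is $v_a\,k[X]$, where $v_a=x^a\theta_a(X)$ is the generator just displayed. We have $D(\NN)=A_1$, and translating $S$ does not change $D(S)$ up to graded isomorphism.

\begin{lemma}\label{model}
{\rm (a)} One has $v_av_b=v_{a+b}\,c_S(a,b;X)$, where $c_S(a,b;X)$ is the product of the $X-j$ over all $j$ such that $j$ and $j+a+b$ are on one side of $S$ and $j+b$ is on the other. The degree of $c_S(a,b;X)$ is symmetric in $a,b$.

\smallskip\noindent
{\rm (b)} The degree $d_S(a)$ of $c_S(-a,a;X)$ is
$$
d_S(a)=|a|+2\,\#\{j\in S:\ j+|a|\notin S\}.
$$
Thus $d_S(a)=|a|$ for large $|a|$, and $d_S(1)=1$ if and only if $S$ is a half-line.
\end{lemma}

\begin{proof}
(a) We have $c_S(a,b;X)=\theta_a(X+b)\theta_b(X)/\theta_{a+b}(X)$, whose degree is symmetric. Let $s_0,s_1,s_2$ be the values of the indicator function of $S$ at $j,\ j+b,\ j+a+b$. The exponent of $X-j$ is
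$$
s_1(1-s_2)+s_0(1-s_1)-s_0(1-s_2)=(s_1-s_0)(s_1-s_2).
$$

(b) By (a), $d_S(a)$ counts the $j$ for which $j$ and $j+|a|$ are on different sides. Those with $j\notin S$ outnumber those with $j\in S$ by $|a|$.
\end{proof}

Given Maya diagrams $S_1,\dots,S_n$, consider the $\ZZ^n$-graded spaces
$$
D=\bigotimes_i D(S_i),\qquad P=\bigotimes_i P(S_i,\NN),\qquad P'=\bigotimes_i P(\NN,S_i).
$$
For a subgroup $L\subset\ZZ^n$, a subscript $L$ denotes the sum of the components with degrees in $L$.

\begin{lemma}\label{morita}
If $L$ has finite index, then $P_L$ is an invertible $(D_L,(A_n)_L)$-bimodule.
\end{lemma}

\begin{proof}
It suffices to show that the ideals $P_LP'_L\subset D_L$ and $P'_LP_L\subset (A_n)_L$ contain $1$. The degree zero part of the first is an ideal of $k[X_1,\dots,X_n]$. For every $a\in L$ it contains the product of all $X_i-j$ such that exactly one of the conditions $j\in S_i$ and $j+a_i\in\NN$ holds. At any given point of $k^n$ this product is nonzero if the $a_i$ are large in absolute value and have suitable signs. Such an $a$ exists in $L$, so the Nullstellensatz applies. The second ideal is treated in the same way.
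\end{proof}

\section{Some properties of gradings of Weyl algebras}

Let a torus $T$ of dimension $r$ act faithfully on $W$. Identify $M$ with $\ZZ^r$ and write $W=\bigoplus_{\chi\in M}W_\chi$. By Theorem~\ref{facts}(a) there are $h_1,\dots,h_r\in W$ with $[h_i,a]=\chi_ia$ for $a\in W_\chi$. A homogeneous component of $h_i$ of nonzero weight would be central. Hence $h_i\in W_0$, and $H=k[h_1,\dots,h_r]$ is a central subalgebra of $W_0$. For $f\in H$ we have
\begin{equation}\label{shift}
f(h)\,a=a\,f(h+\chi)\qquad(a\in W_\chi).
\end{equation}

\begin{lemma}\label{support}
Every $W_\chi$ is nonzero, and the $h_i$ are algebraically independent.
\end{lemma}

\begin{proof}
The weights that occur form a finitely generated monoid $\Sigma$ which generates $M$ as a group. If a nonzero linear form $\gamma$ were nonnegative on $\Sigma$, then $\bigoplus_{\gamma(\chi)>0}W_\chi$ would be a proper nonzero ideal. So $\Sigma$ generates $M\otimes\mathbb R$ as a cone. For $\chi\in\Sigma$ we then have $-m\chi\in\Sigma$ for some $m\geq1$, and so $-\chi\in\Sigma$. Thus $\Sigma=M$.

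Suppose $f(h)=0$, and let $p\in k^r$ be a point of ${\rm Spec}\,H$. By (\ref{shift}), $f(p+\chi)=0$ for all $\chi\in M$. Hence $f=0$.
\end{proof}

\begin{lemma}\label{rank}
One has $r\leq n$. If $r=n$, then $W_0$ has finite rank over $H$.
\end{lemma}

\begin{proof}
Choose $0\neq u_i\in W_{e_i}$ and put $C=\max\deg h_i+\max\deg u_i$. Let $a_1,\dots,a_s\in W_0$ be linearly independent over $H$. The ordered monomials $h^\alpha a_ju^\beta$ with $|\alpha|,|\beta|\leq m$ are linearly independent over $k$. Their degrees are at most $Cm+C'$, where $C'=\max\deg a_j$. Thus
$$
s\binom{m+r}{r}^2\leq\binom{Cm+C'+2n}{2n}.
$$
Letting $m\to\infty$ gives $r\leq n$. For $r=n$ it bounds $s$ in terms of $C$ and $n$.
\end{proof}

From now until the end of \S\ref{bound} we assume that $r=n$. We view $M=\ZZ^n$ as a group of translations of ${\rm Spec}\,H=k^n$.

\section{The subalgebra of weight zero}

\begin{theorem}\label{zero}
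$W_0=H$.
\end{theorem}

Let $Q\subset\DD$ be the localization of $W_0$ at $H\setminus0$. By Lemma~\ref{rank} it is a finite dimensional algebra without zero divisors over the fraction field of $H$. So it is a division ring.

\begin{lemma}
$Q$ is commutative.
\end{lemma}

\begin{proof}
Suppose that $a\in Q$ is not central, and let $m$ be its degree over the centre. After subtracting a central element we may assume that the coefficient of $X^{m-1}$ in its minimal polynomial vanishes. By Theorem~\ref{facts}(d) there are conjugates $a_1,\dots,a_m$ of $a$ with sum $0$. By (\ref{bracket}), $\deg(a-a_j)<\deg a$. Hence $ma=\sum_j(a-a_j)$ has smaller degree than $a$, which is absurd.
\end{proof}

Let $u\in W_\chi$ and $u'\in W_{-\chi}$ be nonzero. For $a\in W_0$ we have $uau^{-1}=(uau')(uu')^{-1}\in Q$. Any two choices of $u$ differ by a factor in the field $Q$. So $\sigma_\chi(a)=uau^{-1}$ defines an action of $M$ on $Q$, and $\sigma_\chi(h_i)=h_i-\chi_i$. Put $\Delta_i=\sigma_{e_i}-1$.

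\begin{lemma}\label{differences}
Every $a\in W_0$ is killed by all sufficiently long products of the operators $\Delta_i$.
\end{lemma}

\begin{proof}
Let $W_0^*$ be the set of $b\in Q$ for which some nonzero $g\in W_0$ satisfies $gb^m\in W_0$ for all $m\geq0$. This is a subring of $Q$. Every nonzero $b\in W_0^*$ has $\deg b\geq0$, since $\deg g+m\deg b\geq0$ for all $m$. The identity
$$
\sigma_\chi(a)^m\,uu'=ua^mu'\in W_0
$$
shows that $\sigma_\chi(a)\in W_0^*$ for all $\chi$. Therefore $\Delta_{i_1}\cdots\Delta_{i_m}a\in W_0^*$. By (\ref{bracket}) this element has degree at most $\deg a-2m$, so it vanishes when $2m>\deg a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero}]
We show by induction on $m$ that an element $a\in Q$ killed by all products of $m$ operators $\Delta_i$ lies in $H$. The case $m=0$ is trivial. For $m>0$, the elements $f_i=\Delta_ia$ lie in $H$ and satisfy $\Delta_if_j=\Delta_jf_i$. On polynomials in the single variable $h_i$, the operator $\Delta_i$ is surjective with kernel $k$. Solving for one variable at a time, we find $g\in H$ with $\Delta_ig=f_i$ for all $i$. Then $a-g$ is fixed by $M$. It commutes with every homogeneous element of $W$, and so lies in $k$.
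\end{proof}

The left ideal $WW_\chi$ is finitely generated, so $W_\chi$ is a finitely generated $H$-module. Multiplication by a nonzero element of $W_{-\chi}$ embeds it in $H$. By (\ref{shift}), its left and right $H$-module structures differ only by a translation.

\section{Weight modules and their chambers}

A {\it weight module} is a $W$-module on which $H$ acts diagonalizably. Let $\mm_p\subset H$ be the ideal of a point $p\in k^n$. The module $W/W\mm_p$ is a weight module with weights in $p+M$. It is generated by its weight space of weight $p$, which has dimension one by Theorem~\ref{zero}. It therefore has a unique simple quotient $L(p)$, and every simple weight module in which $p$ occurs is isomorphic to $L(p)$.

It follows that all weight spaces of $L(p)$ have dimension at most one, and that the supports of the modules $L(p)$ form a partition of $k^n$. We call these supports {\it chambers}. By the simplicity of $L(p)$,
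\begin{equation}\label{chamber}
p\ \mbox{and}\ p+\chi\ \mbox{lie in the same chamber}\iff W_{-\chi}W_\chi\not\subset\mm_p .
\end{equation}
Densities of subsets of a coset $p+M$ are computed with respect to large cubes.

\begin{lemma}\label{density}
There is $\kappa>0$ such that every chamber has lower density at least $\kappa$ in its coset. In particular each coset contains finitely many chambers. Moreover ${\rm Ext}^a_W(L(p),W)=0$ for $a<n$.
\end{lemma}

\begin{proof}
Let $C$ bound the sup norms of the weights of the homogeneous components of all $x_i,\partial_i$. Let $0\neq v\in L(p)$ have weight $p$. Then $\dim F_mW\,v$ is at most the number of points of the chamber of $p$ within distance $Cm$ of $p$. This number is at most $(2Cm+1)^n$. So $d=n$ in Theorem~\ref{facts}(b), and we may take $\kappa=1/(n!\,(2C)^n)$.
\end{proof}

\begin{proposition}\label{free}
Each $W_\chi$ is a free $H$-module of rank one.
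\end{proposition}

\begin{proof}
Fix $p$ and consider the left $W$-modules
$$
N_b={\rm Tor}^H_b(W,H/\mm_p)=\bigoplus_\chi{\rm Tor}^H_b(W_\chi,H/\mm_p).
$$
The summand of index $\chi$ is finite dimensional. By (\ref{shift}) it is the weight space of weight $p+\chi$.

Choose one point in each of the finitely many chambers of $p+M$. Every nonzero subquotient of $N_b$ has a simple subquotient, and hence has a nonzero weight space at one of the chosen points. So $N_b$ has finite length. By Lemma~\ref{density}, ${\rm Ext}^a_W(N_b,W)=0$ for $a<n$.

Inducing the Koszul resolution of $H/\mm_p$ from $H$ to $W$ gives a spectral sequence
$$
{\rm Ext}^a_W(N_b,W)\Longrightarrow{\rm Ext}^{a+b}_H(H/\mm_p,W).
$$
Hence ${\rm Ext}^i_H(H/\mm_p,W_\chi)=0$ for $i<n$, and $W_\chi$ has depth $n$ at every $p$. By the Auslander--Buchsbaum formula it is projective. It is isomorphic to a nonzero ideal of the factorial ring $H$, so it is free.
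\end{proof}

Choose generators $w_\chi$ of $W_\chi$, with $w_0=1$, and write
$$
w_\chi w_\psi=w_{\chi+\psi}\,c(\chi,\psi),\qquad a_\chi=w_{-\chi}w_\chi=c(-\chi,\chi).
$$
These are nonzero elements of $H$, and associativity reads
\begin{equation}\label{cocycle}
c(\chi,\psi+\omega)\,c(\psi,\omega)=c(\chi+\psi,\omega)\cdot c(\chi,\psi)(h+\omega).
\end{equation}

\section{Walls}

In this section we factor the polynomials $c(\chi,\psi)$.

\begin{proposition}\label{walls}
There are an integer $s\geq 0$ and, for $1\leq i\leq s$, a surjective homomorphism $\ell_i:M\to\ZZ$, a scalar $b_i$, a Maya diagram $S_i$ and an integer $m_i\geq1$ with the following properties. Put $X_i=\ell_i(h)-b_i$. The hyperplanes $X_i=j$ $(1\leq i\leq s,\ j\in\ZZ)$ are pairwise distinct, and
\begin{equation}\label{normalform}
c(\chi,\psi)=\varepsilon(\chi,\psi)\prod_{i=1}^s c_{S_i}(\ell_i(\chi),\ell_i(\psi);X_i)^{m_i}
\end{equation}
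for a $2$-cocycle $\varepsilon:M\times M\to k^\times$.
\end{proposition}

Let $Y\subset k^n$ be an irreducible hypersurface. For $\xi,\eta,\zeta\in M$ put
$$
t(\xi,\eta,\zeta)=\ord_{Y+\xi}\,c(\zeta-\eta,\eta-\xi),\qquad
\rho(\xi,\eta)=t(\xi,\eta,\xi)=\ord_{Y+\xi}\,a_{\eta-\xi}.
$$

\begin{lemma}\label{metric}
The function $\rho$ is a pseudometric on $M$, and
\begin{equation}\label{bounds}
0\leq t(\xi,\eta,\zeta)\leq\min\big(\rho(\xi,\eta),\rho(\eta,\zeta)\big).
\end{equation}
Every class of the equivalence relation $\rho=0$ has positive lower density.
\end{lemma}

\begin{proof}
Put $\delta(\xi,\eta)=t(0,\xi,\eta)$. Taking orders along $Y$ in (\ref{cocycle}) gives
$$
t(\xi,\eta,\zeta)=\delta(\xi,\eta)+\delta(\eta,\zeta)-\delta(\xi,\zeta).
$$
Since $\delta(\xi,\xi)=0$, we get $\rho(\xi,\eta)=\delta(\xi,\eta)+\delta(\eta,\xi)$. Therefore
$$
t(\xi,\eta,\zeta)+t(\eta,\xi,\zeta)=\rho(\xi,\eta),\qquad
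t(\xi,\eta,\zeta)+t(\xi,\zeta,\eta)=\rho(\eta,\zeta),
$$
and
\begin{equation}\label{triangle}
t(\xi,\eta,\zeta)+t(\zeta,\eta,\xi)=\rho(\xi,\eta)+\rho(\eta,\zeta)-\rho(\xi,\zeta).
\end{equation}
As $t\geq0$, the first two assertions follow.

Extending the ground field does not change $\rho$, so for the last assertion we may assume that $k$ is uncountable. Choose $p\in Y$ such that, for all $\chi$ and $\xi$, the polynomial $a_\chi$ vanishes at $p+\xi$ only if it vanishes on $Y+\xi$. By (\ref{chamber}), $\rho(\xi,\eta)=0$ if and only if $p+\xi$ and $p+\eta$ lie in the same chamber. Now apply Lemma~\ref{density}.
\end{proof}

We call $Y$ a {\it wall} if $\rho$ is not identically zero. Translates of walls by $M$ are walls. By (\ref{bounds}), every component of the zero set of any $c(\chi,\psi)$ is a wall. If $Y$ is a wall, then $\rho(\xi,\xi+e_j)>0$ for some $\xi$ and $j$. Thus some translate of $Y$ is a component of the zero set of $a_{e_1}\cdots a_{e_n}$, and there are finitely many $M$-orbits of walls.

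\begin{lemma}\label{hyperplane}
A wall $Y$ is a hyperplane $\ell(h)=b$, where $\ell:M\to\ZZ$ is surjective. The relation $\rho=0$ has exactly two classes, namely $\ell^{-1}(S)$ and its complement, for some Maya diagram $S$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset M$ be the stabilizer of $Y$. Then $Y$ is stable under the $k$-span of $\Gamma$, so $\Gamma$ has rank less than $n$. Let $E$ be the set of $\xi$ such that $a_{e_1}\cdots a_{e_n}$ vanishes on $Y+\xi$. It is a finite union of cosets of $\Gamma$. For $\xi\notin E$, the points $\xi$ and $\xi+e_j$ are in the same class.

Let $\Omega\subset M\otimes\mathbb R$ be the complement of a sufficiently wide tube around the subspace $\Gamma\otimes\mathbb R$. A path in $\Omega$ between two lattice points can be followed, at bounded distance, by a path of unit lattice steps avoiding $E$. So the lattice points of a connected component of $\Omega$ all lie in one class. The tube has density zero. By Lemma~\ref{metric}, every class therefore meets $\Omega$.

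There are at least two classes, so $\Omega$ is disconnected. Hence $\Gamma$ has rank $n-1$, the set $\Omega$ consists of two half-spaces, and there are exactly two classes. Moreover $Y$ is a hyperplane $\ell(h)=b$ with $\Gamma=\ker\ell$. Translation by $\Gamma$ preserves $\rho$ and both half-spaces, and so it preserves both classes. The class containing the half-space $\ell\gg0$ is then $\ell^{-1}(S)$ for a Maya diagram $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{walls}]
Let $Y$, $\ell$, $b$, $S$ be as in Lemma~\ref{hyperplane}. The pseudometric $\rho$ takes a constant value $m\geq1$ on pairs of points in different classes. By (\ref{bounds}), $t(\xi,\eta,\zeta)=0$ if $\eta$ is in the class of $\xi$ or of $\zeta$. Otherwise $\xi$ and $\zeta$ are in the same class, and (\ref{bounds}) and (\ref{triangle}) give $t(\xi,\eta,\zeta)=m$.

The hyperplane $Y+\xi$ has equation $\ell(h)-b=\ell(\xi)$. By Lemma~\ref{model}(a), the orbit of $Y$ therefore contributes the factor $c_S(\ell(\chi),\ell(\psi);\ell(h)-b)^m$ to $c(\chi,\psi)$. Taking one wall from each orbit gives (\ref{normalform}). Each factor satisfies (\ref{cocycle}) because $D(S)$ is associative. Hence $\varepsilon$ is a cocycle.
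\end{proof}

\section{An upper bound for the number of walls}\label{bound}

\begin{proposition}\label{basis}
In Proposition~\ref{walls} one has $s=n$ and $m_1=\dots=m_n=1$. The map $\ell=(\ell_1,\dots,\ell_n):M\to\ZZ^n$ is an isomorphism, and the $w_\chi$ can be rescaled so that $\varepsilon=1$.
\end{proposition}

\begin{proof}
We proceed in three steps.

\smallskip\noindent
{\it Step $1$: deforming the walls.} Choose arbitrary polynomials $\varphi_i(X)$ of degree less than $m_i$. Let $k[\nu]$ be the ring of dual numbers, $\nu^2=0$. Define $c_\nu(\chi,\psi)\in H[\nu]$ by replacing each factor $(X_i-j)^{m_i}$ in (\ref{normalform}) with
$$
(X_i-j)^{m_i}+\nu\,\varphi_i(X_i-j).
$$
The two sides of (\ref{cocycle}) involve the same multiset of pairs $(i,j)$, so $c_\nu$ again satisfies (\ref{cocycle}). Together with (\ref{shift}), it defines a graded first order deformation $W_\nu=\bigoplus w_\chi H[\nu]$ of $W$.

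By Theorem~\ref{facts}(a), the Hochschild cocycle of this deformation is a coboundary. The cocycle preserves weights, so it is also the coboundary of the weight preserving part of the same cochain. We obtain a graded $k[\nu]$-isomorphism $\Phi:W_\nu\to W[\nu]$ which is the identity modulo $\nu$.

Both $h_i$ and $\Phi(h_i)$ act on $W_\chi$ by the bracket as multiplication by $\chi_i$. Hence $\Phi(h)=h+\nu\beta$ for some $\beta\in k^n$. Also $\Phi(w_\chi)\in w_\chi(1+\nu H)$. Applying $\Phi$ to the product of $w_{-\chi}$ and $w_\chi$ gives
$$
c_\nu(-\chi,\chi)(h+\nu\beta)\in a_\chi\,(1+\nu H).
$$
This says that
$$
\sum_{(i,j)}\frac{m_i\,\ell_i(\beta)\,(X_i-j)^{m_i-1}+\varphi_i(X_i-j)}{(X_i-j)^{m_i}}\ \in\ H,
$$
where the sum is over the factors of $a_\chi$. The poles of different terms lie on different hyperplanes, and the index $i$ occurs whenever $\ell_i(\chi)\neq0$. Therefore
$$
\varphi_i(X)=-m_i\,\ell_i(\beta)\,X^{m_i-1}\qquad(1\leq i\leq s).
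$$
The $\varphi_i$ were arbitrary. It follows that every $m_i$ equals $1$ and that the $\ell_i$ are linearly independent.

If $\ell_i(\chi)=0$ for all $i$, then $a_\chi\in k^\times$. So $w_\chi$ is a unit and $\chi=0$. Thus $s=n$, the subgroup $L=\ell(M)$ has finite index in $\ZZ^n$, and $H=k[X_1,\dots,X_n]$.

\smallskip\noindent
{\it Step $2$: removing the cocycle.} Let $\Pi$ be the group of all $u\in\DD$ with $\deg(u-1)<0$. By (\ref{bracket}) it contains
$$
(w_\psi w_\chi)^{-1}w_\chi w_\psi=c(\chi,\psi)/c(\psi,\chi).
$$
It also contains each $(X_i-j)/X_i$, because $\deg X_i>0$. By Lemma~\ref{model}(a), the polynomials $c(\chi,\psi)$ and $c(\psi,\chi)$ have equally many factors of index $i$. Hence $\varepsilon(\chi,\psi)/\varepsilon(\psi,\chi)\in\Pi\cap k=\{1\}$. A symmetric cocycle defines an abelian extension of the free abelian group $M$, and so is a coboundary. After rescaling the $w_\chi$ we have $\varepsilon=1$. Now (\ref{normalform}) identifies $W$ with the algebra $D_L$ of \S\ref{maya}.

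\smallskip\noindent
{\it Step $3$: the index.} By Lemma~\ref{morita}, $W$ is Morita equivalent to $(A_n)_L=A_n^G$, where $G={\rm Hom}(\ZZ^n/L,k^\times)\subset T_n$. Theorem~\ref{facts}(c) gives $\ZZ\simeq K_0(W)\simeq\ZZ^{|G|}$. Hence $L=\ZZ^n$.
\end{proof}

\section{Tori of automorphisms of Weyl algebras}

We write ${\rm Pic}(W)$ for the group of isomorphism classes of invertible $W$-bimodules over $k$. Since $W^\times=k^\times$, it contains ${\rm Aut}_k(W)$.

\begin{theorem}\label{structure}
Let a torus $T$ act faithfully on $W=A_n(k)$. Then $\dim T\leq n$. If $\dim T=n$, the following hold.

\smallskip\noindent
{\rm (a)} For a suitable basis of $M$ and suitable Maya diagrams $S_i$, there is a graded isomorphism $W\simeq D(S_1)\otimes\dots\otimes D(S_n)$.

\smallskip\noindent
{\rm (b)} The torus $T$ is conjugate to $T_n$ in ${\rm Pic}(W)$, by the bimodule $P=\bigotimes_iP(S_i,\NN)$.

\smallskip\noindent
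{\rm (c)} The torus $T$ is conjugate to $T_n$ in ${\rm Aut}_k(W)$ if and only if all $S_i$ are half-lines, and this holds if and only if $P$ is a free right $A_n$-module.
\end{theorem}

\begin{proof}
The bound is Lemma~\ref{rank}, and (a) follows from Propositions~\ref{walls} and~\ref{basis}. In the notation of (a),
\begin{equation}\label{degree}
\mbox{the polynomial } a_\chi \mbox{ has degree }\ \textstyle\sum_i d_{S_i}(\chi_i).
\end{equation}

The bimodule $P$ is invertible by Lemma~\ref{morita}. Its grading is compatible with the grading by $T$ on the left and the grading by $T_n$ on the right. So twisting $P$ simultaneously by $t\in T$ and by the corresponding element of $T_n$ does not change its isomorphism class. This is (b).

If all $S_i$ are half-lines, then $P$ is generated by a monomial in the $x_i^{\pm1}$, and so is free. Suppose next that $P$ is free. It is a nonzero submodule of the skew field of fractions of $A_n$, so $P=qA_n$. A homogeneous component of $q$ lies in $P$ and is thus a right multiple of $q$. In a $\ZZ^n$-graded domain the factors of a nonzero homogeneous element are homogeneous. Hence $q$ is homogeneous, and $W\simeq{\rm End}_{A_n}(P)=qA_nq^{-1}\simeq A_n$ as graded algebras. So $T$ is conjugate to $T_n$.

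Finally, if $T$ is conjugate to $T_n$, then $a_\chi$ has degree $1$ for all $\chi$ in some basis of $M$. By (\ref{degree}) and Lemma~\ref{model}(b), each such $\chi$ is some $\pm e_i$ with $S_i$ a half-line. All $i$ occur.
\end{proof}

\begin{remark}
For $S$ not a half-line, $D(S)$ is a graded domain which is Morita equivalent to $A_1$ but not graded isomorphic to it. To exclude such diagrams one therefore needs more than the Morita class of $A_n$. In the two corollaries below this is supplied by root vectors, and in \S\ref{last} by the fibre at $\hbar=0$.
\end{remark}

\begin{corollary}\label{semisimple}
Let $G$ be a connected semisimple group of rank $n$ with no simple factor of rank one. Every faithful action of $G$ on $A_n$ is conjugate in ${\rm Aut}_k(A_n)$ to an action through the group ${\rm Sp}_{2n}$ of linear automorphisms.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{structure} to a maximal torus $T\subset G$. Let $\alpha$ be a root. A root vector for $\pm\alpha$ acts as $\ad(z_{\pm\alpha})$, where $z_{\pm\alpha}=w_{\pm\alpha}g_\pm$ with $g_\pm\in H$. For $f\in H$ let $\deg_\alpha f$ be the degree of $f(h+\tau\alpha)$ in $\tau$. Put
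$$
f=z_{-\alpha}z_\alpha=a_\alpha\cdot g_-(h+\alpha)\,g_+(h).
$$
The element $[z_\alpha,z_{-\alpha}]=f(h-\alpha)-f(h)$ induces the action of a nonzero multiple of the coroot. So it is a polynomial of degree one which is not constant in the direction $\alpha$. Hence $f(h+\tau\alpha)$ is quadratic in $\tau$, with leading coefficient in $k^\times$.

A representative in $G$ of the reflection in $\alpha$ acts on $H$ by an affine transformation that reverses the direction $\alpha$. It takes $w_\alpha$ and $z_\alpha$ to scalar multiples of $w_{-\alpha}$ and $z_{-\alpha}$. Thus $\deg_\alpha g_+=\deg_\alpha g_-$. Every linear factor of $a_\alpha$ is nonconstant in the direction $\alpha$, so (\ref{degree}) gives
$$
2=\sum_id_{S_i}(\alpha_i)+2\deg_\alpha g_+ .
$$
The sum is positive. It therefore equals $2$, and $\deg_\alpha g_\pm=0$. Since the leading coefficient above is a scalar, the $g_\pm$ are scalars. By Lemma~\ref{model}(b), either $\alpha=\pm2e_i$, or $\alpha=\pm e_i\pm e_j$ with $i\neq j$ and $S_i,S_j$ half-lines.

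The roots span $M\otimes\mathbb Q$, so each index $i$ occurs in some root. If it occurred only in $\pm2e_i$, these two roots would form a component of rank one. So all $S_i$ are half-lines, and the graded algebra $W$ is isomorphic to the standard one. Under this isomorphism the $h_i$ and the $z_\alpha$ become elements of degree two whose adjoint action preserves the span of the $x_i,\partial_i$. As $G$ is connected, it preserves this span too.
\end{proof}

\begin{corollary}\label{dixmier}
Let $\phi$ be an endomorphism of $A_n$ such that $\ad\,\phi(x_i\partial_i)$ is diagonalizable on $A_n$ for every $i$. Then $\phi$ is an automorphism.
\end{corollary}

\begin{proof}
These $n$ commuting derivations grade $W$ by a finitely generated subgroup $M\subset k^n$. It contains the weights $\chi^{(i)}$ of the $\phi(x_i)$, which are linearly independent. So $M$ has rank $n$ and Theorem~\ref{structure} applies.

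The element $\phi(\partial_i)\phi(x_i)$ acts on $W_\chi$ by a nonzero additive function of $\chi$. It is therefore a polynomial of degree one in the $h_j$. It is also divisible by $a_{\chi^{(i)}}$. By (\ref{degree}), $\chi^{(i)}=\pm e_j$ for some $j$ with $S_j$ a half-line, and $\phi(x_i),\phi(\partial_i)$ are scalar multiples of $w_{\chi^{(i)}},w_{-\chi^{(i)}}$. Every $j$ occurs, so these elements generate $W$. Finally $\phi$ is injective because $W$ is simple.
\end{proof}

\section{All tori of maximal dimension are conjugate}\label{last}

\begin{theorem}\label{main}
Let a torus $T$ act faithfully on $U=U_n$.

\smallskip\noindent
{\rm (a)} If $T$ fixes $\hbar$, then $\dim T\leq n$. In the case of equality, $T$ is conjugate to $T_n$ in ${\rm Aut}_{k[\hbar]}(U)$.

\smallskip\noindent
{\rm (b)} In general $\dim T\leq n+1$. In the case of equality, $T$ is conjugate to the group of all automorphisms that rescale each of the generators $x_i$ and $y_i$.
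\end{theorem}

Suppose that $T$ fixes $\hbar$. Let $F=k(\hbar)$ and let $K$ be an algebraic closure of $F$. Then $U\otimes_RK\simeq A_n(K)$, so $\dim T\leq n$ by Theorem~\ref{structure}. Assume that $\dim T=n$. Fix a basis $(e_i)$ of $M$ and Maya diagrams $S_i$ such that
$$
U\otimes_RK\simeq\bigotimes_iD(S_i),
$$
where the algebras $D(S_i)$ are taken over $K$. We will show that this decomposition extends over every value of $\hbar$, and that the value $\hbar=0$ forces the $S_i$ to be half-lines.

\begin{lemma}
There are $E_i\in U_0$ such that $[E_i,u]=\hbar\chi_iu$ for all $u\in U_\chi$.
\end{lemma}

\begin{proof}
Identify $U$ with $R[x,y]$ by means of ordered monomials. Then $\hbar^{-1}\ad(y_j)=\partial/\partial x_j$ and $\hbar^{-1}\ad(x_j)=-\partial/\partial y_j$. For an $R$-linear derivation $\theta$ of $U$, the equation $\ad(E)=\hbar\theta$ amounts to
$$
\partial E/\partial y_j=\theta(x_j),\qquad \partial E/\partial x_j=-\theta(y_j).
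$$
Applying $\theta$ to the defining relations of $U$ gives the integrability conditions for this system, so it has a solution. We use this for the derivations $u\mapsto\chi_iu$ and keep the weight zero component of the solution.
\end{proof}

In $U\otimes_RK$ we have $\hbar X_i=E_i-b_i$ for some $b_i\in K$. Hence $U_0\otimes_RF=F[E]$, where $E=(E_1,\dots,E_n)$. The $F[E]$-module $U_\chi\otimes_RF$ becomes free of rank one after extension to $K$. It is therefore invertible, and so free. Since $U$ is free over $R$, we can choose a generator $\omega_\chi\in U_\chi$ whose image in every fibre $U^\lambda$ is nonzero. We take $\omega_0=1$, and denote images in a fibre by a bar.

\begin{lemma}\label{integral}
The $\bar E_i$ are algebraically independent in every fibre, and $U_\chi=\omega_\chi R[E]$ for all $\chi$.
\end{lemma}

\begin{proof}
Each fibre is a graded domain in which all weights occur. For $\lambda\neq0$, independence follows from Lemma~\ref{support}. In $U^0$ we use the Poisson bracket induced by $\hbar^{-1}[\,\cdot,\cdot\,]$. If $f(\bar E)=0$, then
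$$
0=\{f(\bar E),\bar\omega_{e_i}\}=\frac{\partial f}{\partial E_i}(\bar E)\,\bar\omega_{e_i}.
$$
So all partial derivatives of $f$ vanish at $\bar E$, and there is no nonzero relation of least degree.

Now let $u\in U_\chi$. Write $gu=\omega_\chi f(E)$ with $0\neq g\in R$ and $f\in R[E]$ coprime. If $g(\lambda)=0$, then $\bar\omega_\chi\bar f(\bar E)=0$ in $U^\lambda$. So $\hbar-\lambda$ divides $f$, a contradiction. Hence $g\in k^\times$.
\end{proof}

\begin{lemma}\label{product}
We may choose the $E_i$ so that $b_i=0$. Then for every $m\geq1$,
$$
\omega_{-me_i}\,\omega_{me_i}\in k^\times\prod_j(E_i-j\hbar),
$$
where $j$ runs over the $d_{S_i}(m)$ integers for which $j$ and $j+m$ are on different sides of $S_i$.
\end{lemma}

\begin{proof}
The left side lies in $R[E]$. It is a primitive polynomial, because it is nonzero in every fibre. By Lemma~\ref{model} it is a $K^\times$-multiple of $\prod_j(E_i-b_i-j\hbar)$. This monic polynomial thus has coefficients in $F$, and its second coefficient shows that $b_i\in F$.

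Write $b_i=\beta/\alpha$ with $\alpha,\beta\in R$ coprime. By Gauss's lemma,
$$
\omega_{-me_i}\,\omega_{me_i}\in k^\times\prod_j(\alpha E_i-\beta-j\hbar\alpha).
$$
If $\alpha(\lambda)=0$, then $\bar\omega_{e_i}$ is a unit of $U^\lambda$. This is impossible, since the units of $U^\lambda$ are scalars. So $b_i\in R$, and we replace $E_i$ by $E_i-b_i$.
\end{proof}

\begin{proposition}\label{halflines}
Every $S_i$ is a half-line.
\end{proposition}

\begin{proof}
We work in the factorial ring $U^0=k[x,y]$. By Lemma~\ref{integral}, its component of weight $\chi$ is $\bar\omega_\chi k[\bar E]$. Put $d=d_{S_i}(1)$, and choose $m\geq1$ with $d_{S_i}(m)=m$. Write
$$
\bar\omega_{\pm e_i}^{\,m}=\bar\omega_{\pm me_i}\,f_\pm,\qquad f_\pm\in k[\bar E].
$$
Multiplying the two equations and using Lemma~\ref{product}, we find $f_+f_-\in k^\times\bar E_i^{\,m(d-1)}$.

If $S_i$ is not a half-line, then $d\geq3$. So $\bar E_i^{\,m}$ divides $f_+$ or $f_-$, say $f_+$. Then $\bar E_i^{\,m}$ divides $\bar\omega_{e_i}^{\,m}$ in $U^0$, and hence $\bar E_i$ divides $\bar\omega_{e_i}$. The quotient has weight $e_i$, so it lies in $\bar\omega_{e_i}k[\bar E]$. This makes $\bar E_i$ a unit of the polynomial ring $k[\bar E]$, a contradiction.
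\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) After translating the $S_i$ and adding multiples of $\hbar$ to the $E_i$, we may assume that $S_i=\NN$. Put $x_i'=\omega_{e_i}$ and $y_i'=\omega_{-e_i}$. These are $K^\times$-multiples of the standard generators of $\bigotimes_iD(\NN)=A_n(K)$. In particular, those with different indices commute.

By Lemma~\ref{product} we can rescale $y_i'$ by an element of $k^\times$ so that $y_i'x_i'=E_i+\hbar$. Then $y_i'x_i'y_i'=(E_i+\hbar)y_i'=y_i'E_i$, so $x_i'y_i'=E_i$. Thus $[y_i',x_i']=\hbar$. We obtain an $R$-algebra endomorphism $\phi$ of $U$ with $\phi(x_i)=x_i'$ and $\phi(y_i)=y_i'$. It takes the standard grading into the grading defined by $T$.

The map $\phi$ is injective because $U\otimes_RK$ is simple. Its image contains $R[E]$. For $\chi\in M$, the image also contains
$$
\prod_{\chi_i>0}(x_i')^{\chi_i}\prod_{\chi_i<0}(y_i')^{-\chi_i}.
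$$
This element generates $U_\chi\otimes_RF$ over $F[E]$ and is nonzero in every fibre. So it is a $k^\times$-multiple of $\omega_\chi$. By Lemma~\ref{integral}, $\phi$ is surjective. Hence it conjugates $T_n$ to $T$.

(b) The ideal generated by all commutators is $\hbar U$, and $U^\times=k^\times$. So $T$ acts on $\hbar$ through a character. The identity component $T'$ of its kernel has dimension at least $\dim T-1$, and (a) gives $\dim T\leq n+1$.

In the case of equality we may assume by (a) that $T'=T_n$. Then $T$ preserves the weight spaces $U_0$, $U_{e_i}=x_iU_0$ and $U_{-e_i}=y_iU_0$. It must take the generators $x_i$ and $y_i$ of these $U_0$-modules to unit multiples of themselves. The automorphisms with this property form a torus of dimension $n+1$, which therefore equals $T$.
\end{proof}

\begin{thebibliography}{BEY}

\bibitem[BB]{BB} A. Bia\l ynicki-Birula, {\it Remarks on the action of an algebraic torus on $k^n$}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. {\bf 14} (1966), 177--181.

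\bibitem[BEY]{BEY} A. Belov-Kanel, A. Elishev and J.-T. Yu, {\it Automorphisms of Weyl algebra and a conjecture of Kontsevich}, arXiv:1802.01225.

\bibitem[Bj]{Bj} J.-E. Bj\"ork, {\it Rings of differential operators}, North-Holland, 1979.

\bibitem[BK]{BK} A. Belov-Kanel and M. Kontsevich, {\it Automorphisms of the Weyl algebra}, Lett. Math. Phys. {\bf 74} (2005), 181--199.

\bibitem[BR]{BR} J. Bell and D. Rogalski, {\it $\ZZ$-graded simple rings}, arXiv:1310.5406.

\bibitem[BW]{BW} Yu. Berest and G. Wilson, {\it Differential isomorphism and equivalence of algebraic varieties}, arXiv:math/0304320.

\bibitem[CH]{CH} R. C. Cannings and M. P. Holland, {\it Right ideals of rings of differential operators}, J. Algebra {\bf 167} (1994), 116--141.

\bibitem[Di]{Di} J. Dixmier, {\it Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France {\bf 96} (1968), 209--242.

\bibitem[Do]{Do} C. Dodd, {\it The $p$-cycle of holonomic $\mathcal D$-modules and quantization of exact algebraic Lagrangians}, arXiv:1510.05734.

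\bibitem[E]{E} A. Elishev, A. Kanel-Belov, F. Razavinia, J.-T. Yu and W. Zhang, {\it Noncommutative Bia\l ynicki-Birula theorem}, arXiv:1808.04903.

\bibitem[HR]{HR} J. T. Hartwig and D. Rosso, {\it Classification of twisted generalized Weyl algebras over polynomial rings}, arXiv:1903.12105.

\bibitem[J]{J} A. Joseph, {\it The Weyl algebra --- semisimple and nilpotent elements}, Amer. J. Math. {\bf 97} (1975), 597--615.

\bibitem[La]{La} T. Y. Lam, {\it A first course in noncommutative rings}, 2nd ed., Springer, 2001.

\bibitem[Lo]{Lo} C. D. Long, {\it An explicit counterexample to the rank-two Poisson conjecture}, arXiv:2608.23777, Appendix B.

\bibitem[MR]{MR} J. C. McConnell and J. C. Robson, {\it Noncommutative Noetherian rings}, Amer. Math. Soc., 2001.

\bibitem[MV]{MV} I. M. Musson and M. Van den Bergh, {\it Invariants under tori of rings of differential operators and related topics}, Mem. Amer. Math. Soc. {\bf 136} (1998), no.~650.

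\bibitem[PK]{PK} D. H. Peterson and V. G. Kac, {\it Infinite flag varieties and conjugacy theorems}, Proc. Nat. Acad. Sci. U.S.A. {\bf 80} (1983), 1778--1782.

\bibitem[Q]{Q} D. Quillen, {\it Higher algebraic $K$-theory I}, Lecture Notes in Math. {\bf 341}, Springer, 1973, 85--147.

\bibitem[Si]{Si} S. J. Sierra, {\it Rings graded equivalent to the Weyl algebra}, arXiv:0711.1494.

\bibitem[Sr]{Sr} R. Sridharan, {\it Filtered algebras and representations of Lie algebras}, Trans. Amer. Math. Soc. {\bf 100} (1961), 530--550.

\bibitem[SS]{SS} S. P. Smith and J. T. Stafford, {\it Differential operators on an affine curve}, Proc. London Math. Soc. (3) {\bf 56} (1988), 229--259.

\bibitem[St]{St} J. T. Stafford, {\it Endomorphisms of right ideals of the Weyl algebra}, Trans. Amer. Math. Soc. {\bf 299} (1987), 623--639.

\end{thebibliography}

\end{document}
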